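\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{Invariant measures for actions of $SL(n,\Z)$ on homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n\geq 32$. A continuous action of $SL(n,\Z)$ on an $r$-dimensional mod $2$
homology sphere that preserves a probability measure is trivial if $r<n$. More
generally, if $r<2n-1$, the fixed set of a non-trivial action is a mod $2$
cohomology sphere of codimension $n$, and its complement carries no invariant
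probability measure that is compactly supported or mixing. If the action is
$C^1$, the complement carries no invariant probability measure at all.
\end{abstract}

\section{Introduction}

This paper concerns actions of $SL(n,\Z)$ by homeomorphisms on $r$-dimensional
mod $2$ homology spheres. Parwani \cite{Pa} stated that such an action has
finite image when $n>2$ and $r<n-1$, and conjectured that it is trivial.
Bridson and Vogtmann \cite{BV}, who found a gap in his argument, proved both
statements; the smooth case is due to Zimmermann \cite{Zi}. The linear action
on $S^{n-1}$ shows that the bound cannot simply be raised. That action has no
invariant measure, and the Zimmer program predicts that an invariant measure
costs at least one more dimension. We prove this for continuous actions.

\begin{theorem}\label{main1}
Let $n\geq32$ and $r<n$. A continuous action of $SL(n,\Z)$ on an
$r$-dimensional mod $2$ homology sphere that preserves a Borel probability
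measure is trivial.
\end{theorem}

Nothing is assumed about the support of the measure. In this form the bound is
sharp, since the suspended action on $S^n$ has fixed points. If fixed points
are set aside, the range of dimensions can be doubled.

\begin{theorem}\label{main2}
Let $n\geq32$ and $r<2n-1$, and let $SL(n,\Z)$ act continuously and
non-trivially on an $r$-dimensional mod $2$ homology sphere $X$. Then
$r\geq n-1$, and the set $F$ of global fixed points is a generalized sphere of
dimension $r-n$. Moreover:
\begin{enumerate}
\item[(a)] no compact subset of $X-F$ carries an invariant probability measure;
\item[(b)] no invariant probability measure on $X-F$ is mixing, or even ergodic
under the block subgroup $SL(n-10,\Z)$;
\item[(c)] if $X$ is a smooth manifold and the action is $C^1$, there is no
invariant probability measure on $X-F$.
\end{enumerate}
\end{theorem}

In particular, a volume-preserving $C^1$ action on a mod $2$ homology sphere of
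dimension less than $2n-1$ is trivial. This should be compared with the
following theorem, proved in \cite{BFH} for $C^2$ actions and in \cite{BDZ} for
$C^1$ actions.

\begin{theorem}[Brown--Fisher--Hurtado, Brown--Damjanovi\'c--Zhang]
For $n\geq3$, a volume-preserving $C^1$ action of $SL(n,\Z)$ on a closed
manifold of dimension less than $n$ has finite image.
\end{theorem}

The proofs of that theorem depend on the derivative cocycle; see \cite{LM} for
recent progress and \cite{RHW} for analytic actions in dimension $n$. For
homeomorphisms, the theorem of Bridson and Vogtmann has been extended to other
groups and manifolds (see \cite{BGV} and the survey \cite{Ye}), but for
$SL(n,\Z)$ acting on spheres these papers stop at $r<n-1$. Like them, we need
torsion, and we prove nothing about torsion-free subgroups of finite index.

The proof has three parts. Section 2 collects facts about subgroups of
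$SL(n,\Z)$. In section 3 we use Smith theory to attach a sphere $X_W\subset X$
to each rational subspace $W$ of codimension at least five. In section 4 we
show that a relative Euler class obstructs the existence of a homological
section avoiding these spheres. The idea that an invariant measure is a
homological section goes back to Hirsch and Thurston \cite{HT}; we need a
relative class because the real Euler class of $SL(n,\Z)$ vanishes \cite{Su}.
An invariant measure may accumulate on the spheres $X_W$, and without
derivatives we have no bound on how it winds around them. In section 5 we use a
spectral gap to push its cycle away from them, and we prove both theorems.
Section 6 gives some consequences and says what remains open.

\subsection*{Definitions and Notation}

Cohomology is sheaf cohomology, which agrees with singular cohomology on ANRs.
A \emph{generalized sphere} is a compact metric cohomology manifold over $\Z/2$
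with the $\Z/2$-cohomology of a sphere; the empty set is one, of dimension
$-1$. A \emph{mod $2$ homology sphere} is a generalized sphere that is a
finite-dimensional ANR. This class includes the spaces considered in \cite{Pa}.

Throughout, $n\geq32$ and $\Gamma=SL(n,\Z)$. Let $e_1,\dots,e_n$ be the standard
basis, $x_1,\dots,x_n$ the dual basis, and $E_{ij}=1+e_i\otimes x_j$ for
$i\neq j$. For $I\subset[n]=\{1,\dots,n\}$, let $\Gamma_I\cong SL(|I|,\Z)$ be
the block subgroup on the coordinates in $I$, and $D_I$ its group of diagonal
matrices.

A \emph{subspace} is a subspace $W$ of $\Q^n$. We write $G_W$ for its pointwise
stabilizer in $\Gamma$, and $GL(W)$ for the automorphism group of $W\cap\Z^n$.
Bases and primitive functionals on $W$ refer to this lattice. Several subspaces
are \emph{compatible} if they are all spanned by subsets of one basis of $\Z^n$.

Put $m=n-10$, $V=\langle e_1,\dots,e_{10}\rangle$ and
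$W_0=\langle e_{11},\dots,e_n\rangle$. Let
\[
\cN=\{g\in SL(n,\R): x_i\circ g=x_i\text{ for } i\leq10\}
\cong(\R^m)^{10}\rtimes SL(m,\R),
\]
and let $N=\cN\cap\Gamma$, a lattice in $\cN$. The groups $SL(m,\R)$ and
$SL(m,\Z)$ always act on the last $m$ coordinates. Note that $N$ preserves every
subspace containing $W_0$, and that $N$ is normally generated by $SL(m,\Z)$.

\section{Subgroups of $SL(n,\Z)$}

We start with a matrix computation. Let $GL(3,\Z)$ act on the coordinates
$3,4,5$, and embed it in $\Gamma$ by
$g\mapsto\bar g=\mathrm{diag}(\det g,1,g,1,\dots,1)$. Let $GL(2,\Z)$ be its block
on the coordinates $3,4$. A \emph{pair} $\alpha=(v,\phi)$ consists of an integral
vector and an integral functional in the coordinates $3,4,5$ with $\phi(v)=1$.
It defines a reflection $r_\alpha=1-2v\otimes\phi$. Let $\varepsilon$ be the
reflection defined by $(e_5,x_5)$. For $i,j\in\{\pm1\}$, a pair has \emph{type}
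$(i,j)$ if
\[
v=v'+ie_5,\qquad \phi=\phi'+jx_5,
\]
where $v'$ and $\phi'$ are primitive and involve only the coordinates $3,4$.

\begin{lemma}\label{matrix}
\emph{(a)} $GL(2,\Z)$ is transitive on the pairs of each type. The pair
$(e_3+e_5,x_4+x_5)$, of type $(1,1)$, is carried to type $(-1,1)$ by
$E_{53}^{-2}$ and to type $(1,-1)$ by $E_{45}^2$.

\emph{(b)} If $\alpha$ has one of the four types, then $\bar\varepsilon$ lies in
the group $H$ generated by $\Gamma_{[4]}$ and $\bar r_\alpha$.
\end{lemma}

\begin{proof}
(a) We have $\phi'(v')=1-ij\in\{0,2\}$, so $(v',\phi')$ can be moved to
$(e_3,x_4)$ or to $(e_3,2x_3+x_4)$. The two images of the given pair are
$(e_3-e_5,\,2x_3+x_4+x_5)$ and $(e_3+2e_4+e_5,\,x_4-x_5)$.

(b) Choose an integral functional $\psi$ in $x_3,x_4$ with $\psi(v')=1$.
Conjugating $1+e_1\otimes\psi$ by $\bar r_\alpha$ gives
$1+e_1\otimes(2\phi-\psi)$, so $E_{15}^2\in H$. The transposed argument gives
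$E_{51}^2\in H$. Hence $E_{k5}^2$ and $E_{5k}^2$ lie in $H$ for all $k\leq4$.

Now $\bar r_\alpha e_5=(1-2ij)e_5-2jv'$. Since $v'$ is primitive, the matrices
$E_{5k}^{\pm2}$ can change the fifth coordinate of this vector by any multiple
of $4$, so they can make it $-1$. The matrices $E_{k5}^{\pm2}$ then clear the
other coordinates. We obtain $h\in H$ with $h\equiv1\pmod 2$ and $he_5=-e_5$.
The matrix $h\bar\varepsilon\in\Gamma_{[5]}$ fixes $e_5$ and is congruent to $1$
mod $2$. So it is a product of an element of $\Gamma_{[4]}$ and matrices
$E_{5k}^{\pm2}$, and $\bar\varepsilon\in H$.
\end{proof}

The other two lemmas concern $\cN$. The first uses Borel's vanishing theorem
\cite{Bo2}, in the range obtained by Li and Sun \cite{LS}.

\begin{theorem}[Borel, Li--Sun]\label{LS}
If $L$ is a finite-dimensional algebraic representation of $SL_m$ over $\Q$ with
no non-zero invariant vector, then $H^a(SL(m,\Z);L)=0$ for $a\leq m-2$.
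\end{theorem}

\begin{lemma}\label{finite}
The group $H_j\big(N\backslash\cN,\ SL(m,\Z)\backslash SL(m,\R);\Z\big)$ is
finite for $j\leq10$.
\end{lemma}

\begin{proof}
These groups are finitely generated, so we may work over $\Q$. The first space
is a torus bundle over the second, and the second is its zero section. The
homology of the fibre in degree $b$ is $L_b=\Lambda^b((\Q^m)^{10})$. For
$0<b\leq10<m$ the centre of $SL(m,\mathbb C)$ acts on $L_b\otimes\mathbb C$ by a
non-trivial character. By Theorem \ref{LS}, $H_a(SL(m,\Z);L_b)=0$ for
$a\leq10$. The base fibres over the classifying space of $SL(m,\Z)$ with fibre
$SL(m,\R)$ and trivial action on the homology of this fibre, so its homology
with coefficients in $L_b$ vanishes in the same range. The Serre spectral
sequence of the torus bundle now gives the result.
\end{proof}

Since $m\geq22$, we can fix eleven commuting blocks
$H_1,\dots,H_{11}\cong SL(2,\R)$ in $SL(m,\R)$.

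\begin{lemma}\label{gap}
For each $\delta>0$ there are finitely supported probability measures $\nu_i$ on
$H_i$ such that $\|\rho(\nu_i)\|\leq\delta$ for every unitary representation
$\rho$ of $\cN$ with no non-zero invariant vector.
\end{lemma}

\begin{proof}
The block $H_i$ lies in a subgroup $\R^2\rtimes H_i$ of $SL(m,\R)$. A vector
fixed by $\R^2$ is fixed by $SL(m,\R)$, by the Howe--Moore theorem. It is then
fixed by $(\R^m)^{10}$, by Mautner's lemma, so it is zero. When a unitary
representation of $\R^2\rtimes SL(2,\R)$ has no $\R^2$-fixed vector, its
restriction to $SL(2,\R)$ is weakly contained in the regular representation
\cite[Ch.~V]{HoT}. The same then holds for a discrete free subgroup of rank two.
By Kesten's theorem, simple random walk on that subgroup has norm at most
$\sqrt3/2$ in $\rho$. Let $\nu_i$ be a high convolution power of this walk.
\end{proof}

\section{Actions on homology spheres}

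We need two classical results. They can be found in \cite{Bo1} and \cite{Br};
see also \cite[\S4]{BV}.

\begin{theorem}[Smith theory and duality]\label{smith}
Let $Y$ be a generalized sphere.
\begin{enumerate}
\item[(a)] The fixed set of a finite $2$-group acting on $Y$ is a generalized
sphere.
\item[(b)] Let $Y'\subset Y$ be a generalized sphere of codimension $k$. If $k=0$
then $Y'=Y$. If $k>0$ then $Y-Y'$ has the $\Z/2$-cohomology of $S^{k-1}$.
\item[(c)] An involution of $Y$ whose fixed set has codimension one interchanges
the two components of the complement of that set.
\end{enumerate}
\end{theorem}

\begin{theorem}[Borel]\label{borel}
Let an elementary abelian $2$-group $D$ act on a generalized sphere $Y$. For each
non-trivial character $\chi$ of $D$ put $k_\chi=\dim Y^{\ker\chi}-\dim Y^D$. Then
for each subgroup $D'$ of $D$,
\[
\dim Y-\dim Y^{D'}=\sum_{\chi|_{D'}\neq1}k_\chi .
\]
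\end{theorem}

This follows from the formula in \cite[Ch.~XIII]{Bo1}, applied to $D$ acting on
$Y$ and on $Y^{D'}$. We combine it with the symmetry coming from the normalizer
of $D$, as in Hsiang's theory of weight systems \cite{Hs}.

\begin{lemma}\label{trivial}
Let $j\geq3$, and let $SL(j,\Z)$ act on a generalized sphere of dimension less
than $2^{j-1}-2$. If the diagonal matrices act trivially, the action is trivial.
\end{lemma}

\begin{proof}
Each elementary matrix is conjugated to its inverse by a diagonal matrix, so its
square acts trivially. Thus $E_{12},\dots,E_{1j}$ define an action of
$(\Z/2)^{j-1}$. Its $2^{j-1}-1$ non-trivial characters are permuted transitively
by $SL(j-1,\Z)$, so the numbers $k_\chi$ are all equal. By Theorem \ref{borel}
they are zero, and $E_{12}$ acts trivially. Its conjugates generate the group.
\end{proof}

\emph{From here to the end of section 5, $\Gamma$ acts non-trivially on a mod $2$
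homology sphere $X$ of dimension $r<2n-1$.} For $|I|\geq2$ let $Y_I$ be the fixed
set of $D_I$.

\begin{lemma}\label{blocks}
$Y_I$ has codimension $|I|$, and $Y_I\cap Y_J=Y_{I\cup J}$. If $|I|\geq4$, then
$Y_I$ is the fixed set of $\Gamma_I$. In particular $F=Y_{[n]}$ is a generalized
sphere of dimension $r-n\geq-1$.
\end{lemma}

\begin{proof}
Characters of $D_{[n]}$ correspond to subsets of $[n]$ up to complementation.
Conjugation by signed permutation matrices shows that $k_\chi$ depends only on
the size of the subset. The sum of all $k_\chi$ is at most $r+1<2n$, and each
size from $2$ to $n/2$ accounts for at least $2n$ characters. So $k_\chi=0$
except for the $n$ coordinate characters, whose common value is $0$ or $1$. The
value $0$ is excluded by Lemma \ref{trivial}. The first two assertions now follow
from Theorems \ref{borel} and \ref{smith}(b). For the same reason, if $|I|$ is
even then $Y_I$ is the fixed set of the central involution of $\Gamma_I$, so
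$\Gamma_I$ preserves $Y_I$.

Observe that if $\Gamma_I$ fixes $Y_I$ pointwise for all $I$ of one size, then it
does so for all larger $I$, because $\Gamma_I$ is generated by elementary
matrices. Lemma \ref{trivial} applies when $|I|$ is the even one of $n-2$ and
$n-1$. So $\Gamma_I$ fixes $Y_I$ when $|I|\geq n-1$.

It remains to treat $|I|=4$. Let $t\in\Gamma_I$ be an involution and let $Y'$ be
its fixed set in $Y_I$. This is a generalized sphere, and it contains
$Y_{[n]-\{j\}}$ for every $j\notin I$. The group $D_{[n]-I}$ acts on $Y'$ with
fixed set $F$, and each of its $n-4$ coordinate characters has $k_\chi\geq1$.
Hence $\dim Y'\geq\dim F+n-4=\dim Y_I$, and $t$ fixes $Y_I$. Every elementary
matrix in $\Gamma_I$ is a product of two involutions of $\Gamma_I$, so $\Gamma_I$
fixes $Y_I$.
\end{proof}

So far we cannot tell the linear action from its dual. The next result shows that
every action resembles one of the two.

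\begin{proposition}\label{spheres}
After composing the action with the inverse transpose automorphism if necessary,
the following holds. For each subspace $W$ of codimension $k\geq5$, the fixed set
$X_W$ of $G_W$ is a generalized sphere of codimension $k$. If
$W=\langle e_j:j\notin I\rangle$ then $X_W=Y_I$. If $W$ and $W'$ are compatible
then $X_W\cap X_{W'}=X_{W\cap W'}$.
\end{proposition}

\begin{proof}
Let $A$ and $B$ be the fixed sets in $Y_{[4]}$ of $E_{45}$ and $E_{54}$
respectively. Both contain $Y_{[5]}$. We first show that one of them equals
$Y_{[5]}$.

The group $GL(3,\Z)$ of section 2 acts on $Y_{[2]}$, where $\bar\varepsilon$ has
the fixed set $Y_{\{1,2,5\}}$, of codimension one. Let $s$ be the function on
$Y_{[2]}$ equal to $0$ on this set and to $1$ and $-1$ on its two sides. Then
$s\circ\bar\varepsilon=-s$. The group $GL(3,\Z)$ is transitive on pairs, and the
stabilizer of $(e_5,x_5)$ is $GL(2,\Z)$. This stabilizer commutes with
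$\varepsilon$ and fixes the points of $Y_{[4]}-Y_{[5]}$, so it preserves $s$. We
may therefore define $s_\alpha=s\circ\bar g^{-1}$ for $\alpha=g(e_5,x_5)$. The
function $s_\alpha$ vanishes exactly on the fixed set of $\bar r_\alpha$, it is
locally constant elsewhere, and $s_{-\alpha}=-s_\alpha$.

By Lemma \ref{matrix}(a), the restriction $f_{i,j}$ of $s_\alpha$ to $Y_{[4]}$ is
the same for all $\alpha$ of type $(i,j)$. By Lemma \ref{matrix}(b), it does not
vanish on $Y_{[4]}-Y_{[5]}$. Also
$f_{i,j}\circ\bar\varepsilon=f_{-i,-j}=-f_{i,j}$. So the product
$f_{1,1}f_{-1,1}$ is invariant under $\bar\varepsilon$, which interchanges the two
components of $Y_{[4]}-Y_{[5]}$. The product is therefore constant on that set.
Points of $B$ are fixed by $E_{53}$, and points of $A$ by $E_{45}$. So Lemma
\ref{matrix}(a) gives
\[
f_{1,1}=f_{-1,1}\ \text{ on }B,\qquad
f_{1,1}=f_{1,-1}=-f_{-1,1}\ \text{ on }A .
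\]
Hence $A$ and $B$ cannot both meet $Y_{[4]}-Y_{[5]}$. The inverse transpose
preserves every $D_I$ and $\Gamma_I$ and interchanges $A$ and $B$. So we may
assume that $A=Y_{[5]}$.

Now $Y_{[5]}$ is the fixed set of $\langle\Gamma_{[4]},E_{45}\rangle$, and
$E_{65}$ commutes with this group. So
$\langle\Gamma_{[5]},E_{65}\rangle\cong\Z^5\rtimes\Gamma_{[5]}$ acts on $Y_{[5]}$.
It acts trivially, because it is normally generated by $\Gamma_{[5]}$.
Conjugating by signed permutations, we see that $E_{ji}$ fixes $Y_I$ whenever
$|I|\geq5$ and $i\in I$. These matrices generate $G_W$ for
$W=\langle e_j:j\notin I\rangle$, and $G_W\supset D_I$. So $X_W=Y_I$. The rest
follows from Lemma \ref{blocks} by a change of basis.
\end{proof}

The statements of Theorem \ref{main2} are unchanged by the inverse transpose, so
we assume the conclusion of Proposition \ref{spheres} from now on. Clearly
$\gamma X_W=X_{\gamma W}$ and $X_0=F$, and the stabilizer of $W$ acts on $X_W$
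through its quotient $GL(W)$. That quotient contains reflections, and we use them
to recover angular coordinates on $X_W$.

\begin{lemma}\label{signs}
Let $W$ have codimension at least $5$ and dimension $d\geq3$.
\begin{enumerate}
\item[(a)] For the primitive functionals $\phi$ on $W$ there are functions
$s_\phi:X_W\to\{-1,0,1\}$ such that $s_\phi$ vanishes exactly on $X_{\ker\phi}$
and is locally constant elsewhere, $s_{-\phi}=-s_\phi$, and
$s_{\phi\circ g^{-1}}(gy)=s_\phi(y)$ for $g\in GL(W)$.
\item[(b)] Let $W'$ have codimension two in $W$. There is a continuous map $\pi$
from $X_W-X_{W'}$ to the circle of rays in $(W/W')\otimes\R$. It is equivariant
under the stabilizer of $W'$ in $GL(W)$, and $s_\phi(y)\,\phi\geq0$ on $\pi(y)$
for every primitive $\phi$ vanishing on $W'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For one $\phi$, label the two components of $X_W-X_{\ker\phi}$ by $\pm1$. The
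stabilizer of $\phi$ is $\Z^{d-1}\rtimes GL(d-1,\Z)$. It is generated by the
conjugates of $GL(d-1,\Z)$, and each of these fixes a vector $v$ with
$\phi(v)=1$. Such a conjugate fixes the non-empty set $X_{\Q v}-F$ pointwise, and
this set misses $X_{\ker\phi}$. So the stabilizer preserves the labels, and we can
transport them by $GL(W)$. In a basis with $\phi$ as a coordinate, the reflection
negating that coordinate has fixed set $X_{\ker\phi}$ in $X_W$. So
$s_{-\phi}=-s_\phi$ by Theorem \ref{smith}(c).

(b) Let $\Phi\cong\Z^2$ be the lattice of integral functionals vanishing on $W'$.
Suppose that $\phi_1+\phi_2+\phi_3=0$ and that any two of these form a basis of
$\Phi$. Write $s_1,s_2,s_3$ for their sign functions. Two of these vanish together
only on $X_{W'}$. Some transvection fixing $\ker\phi_1$ pointwise carries $\phi_2$
to $-\phi_3$, so $s_2=-s_3$ wherever $s_1=0$. The same holds with the indices
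permuted. It follows that $\{s_1=s_2=s_3=1\}$ is a proper open and closed subset
of $X_W-X_{W'}$. This space is connected, so the subset is empty.

Fix $y\in X_W-X_{W'}$. We have shown that if $\phi,\psi$ is a basis of $\Phi$ with
$s_\phi(y),s_\psi(y)\geq0$, then $s_{\phi+\psi}(y)=1$. By repeated Farey
subdivision, the sign at $y$ is then $1$ throughout the open cone spanned by
$\phi,\psi$, and $-1$ in the opposite cone. Choose such a basis, and subdivide the
cone spanned by $\psi,-\phi$. The sign is constant inside one half, and we
subdivide the other half again. Nested Farey cones shrink to a ray, so the sign
changes only once between $\psi$ and $-\phi$. Thus there is a unique ray $\pi(y)$
such that $s_\chi(y)=1$ for every primitive $\chi\in\Phi$ that is positive on
$\pi(y)$. Uniqueness gives equivariance. If $\chi>0$ on $\pi(y)$, then $s_\chi=1$
near $y$, so $\chi\geq0$ on $\pi(y')$ for $y'$ near $y$. This gives continuity.
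\end{proof}

\begin{definition}
A subspace is \emph{admissible} if it contains $W_0$ and has codimension at least
$5$.
\end{definition}

\begin{lemma}\label{nomeasure}
If $W$ is admissible, every finite $N$-invariant measure on $X_W$ is carried by
$F$.
\end{lemma}

\begin{proof}
Choose coordinates $y_1,\dots,y_d$ on $W\cap\Z^n$ such that $y_{m+1},\dots,y_d$
vanish on $W_0$. The image of $N$ in $GL(W)$ contains the block $SL(2,\Z)$ on
$y_1,y_2$, which preserves no non-zero finite measure on the circle. By Lemma
\ref{signs}(b), our measure is carried by $X_{\ker y_1}$. The $N$-orbit of $y_1$
contains $y_1,\dots,y_m$ and $y_1+y_j$ for all $j>m$. These functionals form a
basis, so the corresponding hypersurfaces meet in $X_0=F$.
\end{proof}

\begin{lemma}\label{transversal}
Let $U=X-\bigcup X_W$, the union being over a non-empty finite family of
compatible admissible subspaces. For every $k\geq1$ the restriction map
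$H^*(U;\Z/2^k)\to H^*(U\cap X_V;\Z/2^k)$ is an isomorphism.
\end{lemma}

\begin{proof}
By the five lemma we may take $k=1$. Since $X_W\cap X_{W'}=X_{W\cap W'}$,
induction with the Mayer--Vietoris sequence reduces us to a single subspace $W$,
of codimension $c$ say. Then $U$ and $U\cap X_V=X_V-X_{V\cap W}$ both have the
cohomology of $S^{c-1}$. The second space is the fixed set in the first of the
diagonal subgroup $D$ of $SL(m,\Z)$. Relative to a fixed point, the equivariant
cohomology of each space is a free $H^*(BD;\Z/2)$-module on one generator of
degree $c-1$. The restriction map between these modules is non-zero, by the
localization theorem \cite[Ch.~III]{Hs}. So it sends generator to generator, and
hence it is an isomorphism in ordinary cohomology.
\end{proof}

\section{A relative Euler class}

Let $S_0$ be the compact surface obtained by truncating the cusps of the modular
curve of level $3$, and let $C=\partial S_0$. The inclusion
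$\pi_1S_0\subset SL(2,\Z)$ defines a flat oriented plane bundle $\xi$. Its holonomy
around each boundary circle is unipotent, so over $C$ it has a trivial flat
rational line subbundle $\ell$. The projectivization of $\xi$ is the unit tangent
bundle of $S_0$, and $\ell$ corresponds to the outward normal. Since
$\chi(S_0)=-2$, the Poincar\'e--Hopf theorem shows that the Euler class of $\xi$,
relative to a non-zero section of $\ell$, generates $H^2(S_0,C;\Z)$.

Let $S$ be the double of $S_0$, and extend $\xi$ over $S$ by the folding map. Put
\[
M=S\times S\times S\times S\times S,\qquad\Lambda=\pi_1M .
\]
The holonomy maps $\Lambda$ to $SL(2,\Z)^5\subset\Gamma$, acting on $V=(\Q^2)^5$.
Thus $\Lambda$ acts on $X$. It also acts on $\cN$ by conjugation, preserving $N$
and centralizing $SL(m,\R)$.

Tildes will denote universal covers of $S$ and $M$, and preimages in them. For
$q\in\wt C$ let $\ell(q)\subset\Q^2$ be the line given by $\ell$, and for
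$q\in\wt S-\wt C$ put $\ell(q)=0$. For $p=(p_1,\dots,p_5)\in\wt M$ the subspace
\[
W(p)=\ell(p_1)\oplus\dots\oplus\ell(p_5)\oplus W_0
\]
is admissible. We have $W(\lambda p)=\lambda W(p)$, and $W(p')\subset W(p)$ for
$p'$ near $p$. So
\[
P=\{(p,x)\in\wt M\times X:\ x\notin X_{W(p)}\}
\]
is open. The group $N\rtimes\Lambda$ acts freely and properly on $\cN\times P$ by
\[
\eta(g,p,x)=(\eta g,p,\eta x),\qquad
\lambda(g,p,x)=(\lambda g\lambda^{-1},\lambda p,\lambda x)
\]
for $\eta\in N$ and $\lambda\in\Lambda$. Let $O$ be the quotient. It is a locally
compact ANR, and it projects to $M$.

\begin{proposition}\label{obstruction}
The map $H_{10}(O;\R)\to H_{10}(M;\R)$ is zero.
\end{proposition}

\begin{proof}
Let $\kappa_i\in H^2(M;\Z)$ be the pullback of the generator from the $i$-th
factor, and let $\kappa=\kappa_1\cdots\kappa_5$. Put $P_V=P\cap(\wt M\times X_V)$
and $Q=\Lambda\backslash P_V$.
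\smallskip

STEP 1: $\kappa$ pulls back to zero in $H^{10}(Q;\Z)$.

Let $V_i(p)\subset V$ consist of the vectors whose $i$-th component lies in
$\ell(p_i)$. Then $X_V\cap X_{W(p)}=\bigcap_iX_{V_i(p)}$. So $Q$ is covered by the
five open sets $Q_i=\{[p,x]:x\notin X_{V_i(p)}\}$, and it suffices to show that
$\kappa_i$ vanishes on $Q_i$.

Apply Lemma \ref{signs}(b) to $V$ and the kernel of its $i$-th projection to
$\Q^2$. We obtain a nowhere zero section $\pi$ of the pullback of $\xi$ to $Q_i$.
Over a point with $p_i\in\wt C$, write $V_i(p)=\ker\phi$. Then $s_\phi(x)\neq0$,
and $\pi$ lies in the closed half-plane $\{s_\phi(x)\phi\geq0\}$. This half-plane
is bounded by $\ell$ and is locally constant in $(p,x)$. So over $C$ the section
$\pi$ is homotopic, through nowhere zero sections, to the chosen section of
$\ell$: move it linearly to an interior vector of the half-plane, and from there
to $\ell$. Hence the generator of $H^2(S_0,C;\Z)$ pulls back to zero on the part
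of $Q_i$ over $(S_0,C)$. By excision, $\kappa_i$ vanishes on $Q_i$.
\smallskip

STEP 2: $H^*(P;\Z/2^k)\to H^*(P_V;\Z/2^k)$ is an isomorphism.

Let $A$ be an open tubular neighbourhood of $C$ in $S$. For $I\subset[5]$ consider
the components $T$ of
\[
\prod_{i\in I}\wt A\times\prod_{i\notin I}(\wt S-\wt C).
\]
Each of them determines lines $\ell_i$ for $i\in I$. Let $P_I$ be the union of the
sets $T\times(X-X_W)$, where $W=W_0\oplus\bigoplus_{i\in I}\ell_i$. The sets $P_I$
form a finite open cover of $P$. Every intersection of them is a disjoint union of
sets $T'\times U$, with $T'$ contractible and $U$ as in Lemma \ref{transversal}.
The claim follows from that lemma and the Mayer--Vietoris sequence.

Since $SL(m,\Z)$ fixes $P_V$ pointwise, it acts trivially on $H^*(P;\Z/2^k)$.
Therefore so does its normal closure $N$.
\smallskip

STEP 3: passage to $O$.

Let $O_0\subset O$ be the image of $SL(m,\R)\times P$. It contains
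$(SL(m,\Z)\backslash SL(m,\R))\times Q$. By Step 2 and the spectral sequence of a
covering, these two spaces have the same cohomology with coefficients $\Z/2^k$. By
Step 1, $\kappa$ vanishes in $H^{10}(O_0;\Z/2^k)$. So its image in
$H^{10}(O;\Z/2^k)$ comes from $H^{10}(O,O_0;\Z/2^k)$.

We claim that the last group is killed by a positive integer $a$ independent of
$k$. Let
\[
B=(N\rtimes\Lambda)\backslash(\cN\times\wt M),\qquad
B_0=(SL(m,\Z)\backslash SL(m,\R))\times M .
\]
Since $\wt M$ is contractible, $O$ is homotopy equivalent to
$(N\rtimes\Lambda)\backslash(\cN\times\wt M\times P)$. This is a flat bundle over
$B$ with fibre $P$, and $O_0$ corresponds to its restriction to $B_0$. In turn,
$(B,B_0)$ is a bundle pair over $M$ whose fibre is the pair in Lemma \ref{finite}.
On that fibre the local systems $H^b(P;\Z/2^k)$ are constant, by Step 2. By Lemma
\ref{finite} and the universal coefficient theorem, one positive integer kills the
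cohomology of the fibre pair in degrees at most $10$, for all constant
coefficients. The claim follows from the Serre spectral sequences of the two
bundles.

Thus for $z\in H_{10}(O;\Z)$ the integer $a\langle\kappa,z\rangle$ is divisible by
every power of $2$. So $\langle\kappa,z\rangle=0$.
\end{proof}

\section{Actions with an invariant measure}

\begin{definition}
Let $\mu$ be a $\Gamma$-invariant probability measure on $X$, and let
$\mu=\int\mu_t\,dt$ be its ergodic decomposition under $N$. We call $\mu$
\emph{tight} if, for every finite union $\Sigma$ of spheres $X_W$ with $W$
admissible and every $\epsilon>0$, there is a compact set $K\subset X-\Sigma$ with
$\mu_t(K)\geq1-\epsilon$ for almost every $t$.
\end{definition}

We will use measure homology, in which a chain is a compactly supported finite
signed Borel measure on the space of singular simplices. For a space homotopy
equivalent to a locally finite polyhedron, such as $O$, the natural map from real
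singular homology to measure homology is an isomorphism \cite{Ha,Za}.

The next argument borrows two ideas. Correcting a chain locally by means of
expansion is in the spirit of the work on cosystolic expanders in \cite{KKL,EK}.
The function that makes the corrections converge is a drift function of the kind
used in \cite{EM}.

\begin{proposition}\label{nottight}
No $\Gamma$-invariant probability measure on $X$ is tight.
\end{proposition}

\begin{proof}
Suppose that $\mu$ is tight. We construct a measure cycle in $O$ that projects to
the fundamental class of $M$, contrary to Proposition \ref{obstruction}.

Let $\Omega=N\backslash(\cN\times X)$. Haar measure on $\cN$, together with $\mu$
or $\mu_t$, gives probability measures $\hat\mu$ and $\hat\mu_t$ on $\Omega$. The
group $\cN$ acts on $\Omega$ on the right, and $\hat\mu_t$ is invariant and ergodic
for this action. The group $\Lambda$ acts by
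$\lambda[g,x]=[\lambda g\lambda^{-1},\lambda x]$. It preserves $\hat\mu$ and
commutes with the right action of $SL(m,\R)$. The space $O$ is an open subset of
$\Lambda\backslash(\wt M\times\Omega)$.
\smallskip

STEP 1: cells and chains.

Triangulate $M$, order its vertices, and lift to $\wt M$. Let $S_i\subset H_i$ be
finite sets, to be chosen in Step 3. A \emph{cell} is a triple
\[
c=(\sigma,\omega,(s_i)_{i\in I}),
\]
where $\sigma$ is a simplex of $\wt M$, $\omega\in\Omega$, $I\subset[11]$ and
$s_i\in S_i$. We regard it as a copy of $\sigma\times[0,1]^I$. Its face $t_i=0$ is
obtained by deleting $s_i$, and its face $t_i=1$ by also replacing $\omega$ with
$\omega s_i$. This is consistent because the groups $H_i$ commute. The vertices of
$c$ are the pairs $(v,\omega\prod_{i\in J}s_i)$, with $v$ a vertex of $\sigma$ and
$J\subset I$.

Modulo $\Lambda$, the cells form finitely many copies of $\Omega$. A \emph{chain}
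is a finite signed Borel measure on this space. Let $z_0$ be the product of the
fundamental cycle of $M$ with $\hat\mu$; it is carried by cells with
$I=\emptyset$. It is a $10$-cycle because $\hat\mu$ is $\Lambda$-invariant. Let
$\mathrm{pr}$ be the chain map to the simplicial chains of $M$ which sends $c$ to
$\sigma$ if $I=\emptyset$, and to $0$ otherwise. Then $\mathrm{pr}\,z_0=[M]$.
\smallskip

STEP 2: moving a chain off a set of vertices.

Suppose that a $\Lambda$-invariant Borel set of vertices has been declared
\emph{bad}, and call the others \emph{good}. Let $g=(g_i)\in\prod S_i$. For a
vertex $y=(v,\omega)$ and $J\subset[11]$ write
$yg_J=(v,\omega\prod_{i\in J}g_i)$. We construct a $\Lambda$-equivariant Borel
chain map $R_g$ in dimensions at most $10$, with the following properties.
\begin{enumerate}
\item[(i)] $R_gc$ is a sum of at most $C_0$ cells with signs. Here $C_0$ is an
absolute constant, independent of the sets $S_i$ and of the bad set.
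\item[(ii)] $R_gc=c$ if all vertices of $c$ are good.
\item[(iii)] Each vertex of a cell of $R_gc$ is either a good vertex of $c$, or is
$yg_J$ for a vertex $y$ of $c$ and a non-empty $J$.
\item[(iv)] $\mathrm{pr}\,R_g=\mathrm{pr}$.
\end{enumerate}

The \emph{shape} of $c$ consists of $d=\dim\sigma$, the set $I$, and the set
$\beta$ of corners of $\Delta^d\times[0,1]^I$ at which $c$ has a bad vertex. There
are finitely many shapes. For each shape form the product complex
\[
L=\Delta^d\times T_1\times\dots\times T_{11},\qquad
T_i=\begin{cases}[-1,2]&i\in I,\\ [-1,0]&i\notin I,\end{cases}
\]
where the intervals are subdivided at the integers. Label the directed edge
$0\to1$ of $T_i$ by $s_i$, and the directed edges $0\to-1$ and $1\to2$ by $g_i$.
Placing $\omega$ at the origin, we obtain a map from the cells of $L$ to our cells.
It commutes with the boundary and sends $\Delta^d\times[0,1]^I$ to $c$. Let
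$L_\beta$ consist of the cells of $L$ with no vertex in $\beta$. The complex
$L_\beta$ for a face of $c$ embeds in that for $c$, preserving labels and
directions; for the face $t_i=1$, identify $[-1,0]$ with $[1,2]$ by $t\mapsto1-t$.

If $\dim c\leq10$, there is some $j\notin I$. Write $L=L'\times T_j$. Since
$\beta\subset L'\times\{0\}$, the complex $L_\beta$ deformation retracts along
$T_j$ onto $L'\times\{-1\}$. So $L_\beta$ is contractible.

We now choose a cellular chain in $L_\beta$ for each shape, by induction on the
dimension. If $\beta=\emptyset$, take the cell $\Delta^d\times[0,1]^I$ itself. For
a bad vertex, take any vertex of $L_\beta$. In all other cases, take a chain whose
boundary is the signed sum of the chains already chosen for the faces. Let $R_gc$
be the image of the chosen chain. Then (i)--(iii) hold. For (iv), it follows by
induction that $\mathrm{pr}(R_gc-c)$ is a cycle in the simplex $\sigma$. Its
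dimension is at least $\dim\sigma$, and in dimension zero its augmentation is
zero. So it vanishes.
\smallskip

STEP 3: a drift function.

Put $\theta=2^{-24}/C_0$. Take $\nu_i$ from Lemma \ref{gap} with
$\delta=\theta/22$, let $S_i$ be its support, and put
$A_if(\omega)=\int f(\omega s)\,d\nu_i(s)$. For almost every $t$,
\begin{equation}\label{eqgap}
\Big\|A_if-\int f\,d\hat\mu_t\Big\|_{L^2(\hat\mu_t)}
\leq\frac{\theta}{22}\,\|f\|_{L^2(\hat\mu_t)} .
\end{equation}

Choose a representative of each $\Lambda$-orbit of vertices of $\wt M$. Let
$\Sigma$ be the union of the spheres $X_{W(p)}$ for $p$ in the closed stars of
these representatives. This is a finite union. Put
$\hat\Sigma=N\backslash(\cN\times\Sigma)$. By tightness there is a compact set
$\hat K\subset\Omega-\hat\Sigma$ with
\[
\hat\mu_t(\Omega-\hat K)\leq\theta^2/4\quad\text{for almost every }t .
\]
Indeed, take the image of $K'\times K$, where $K$ is given by tightness and $K'$ is
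a compact subset of nearly full measure in a fundamental domain for $N$ in $\cN$.

Let $\psi_0$ be the indicator function of $\Omega-\hat K$, and put
\[
\psi_{k+1}=\psi_0+\sum_{i=1}^{11}\max(\theta^{-1}A_i\psi_k-1,\,0).
\]
These Borel functions increase to a limit $\psi:\Omega\to[0,\infty]$. Suppose that
$\|\psi_k\|\leq\theta$ in $L^2(\hat\mu_t)$. Then
$\int\psi_k\,d\hat\mu_t\leq\theta$, so the $i$-th summand is at most
$\theta^{-1}|A_i\psi_k-\int\psi_k\,d\hat\mu_t|$. By \eqref{eqgap},
$\|\psi_{k+1}\|\leq\theta/2+11\theta/22=\theta$. Hence $\psi$ is
$\hat\mu$-integrable. It satisfies $\psi\geq1$ off $\hat K$, and
$A_i\psi\leq\theta\psi+\theta$ everywhere. Iterating the last inequality gives
\begin{equation}\label{drift}
\Big(\prod_{i\in J}A_i\Big)\psi\leq\theta\psi+2\theta
\qquad\text{for }J\neq\emptyset .
\end{equation}

Define $\psi$ on vertices by $\psi(\lambda v,\lambda\omega)=\psi(\omega)$, where $v$
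is one of the representatives. Declare a vertex bad if $\psi\geq1$ there.
\smallskip

STEP 4: iteration.

Let $\Psi(c)$ be the largest value of $\psi$ at a bad vertex of $c$, or $0$ if there
is none. For a chain $z$ put $\Psi(z)=\int\Psi\,d|z|$. Let $R$ be the average of
$R_g$ with respect to $\nu_1\times\dots\times\nu_{11}$.

Let $c$ be a $10$-cell with a bad vertex. Then $\Psi(c)\geq1$, and
$\psi(y)\leq\Psi(c)$ at each of its at most $2^{10}$ vertices $y$. By (i) and (iii),
\[
\Psi(R_gc)\leq C_0\sum_y\sum_{J\neq\emptyset}\psi(yg_J).
\]
Averaging over $g$ and using \eqref{drift}, we get
\[
\Psi(Rc)\leq 2^{21}C_0\cdot3\theta\,\Psi(c)\leq\tfrac12\Psi(c).
\]
By (ii), this inequality also holds when $c$ has no bad vertex.

Put $z_k=R^kz_0$. Then $\Psi(z_k)\leq2^{-k}\Psi(z_0)$, and $\Psi(z_0)$ is finite
because $\psi$ is integrable. The total variation of $z_{k+1}-z_k$ is at most
$(C_0+1)\Psi(z_k)$. So the $z_k$ converge in total variation to a cycle $z$. This
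cycle is carried by cells all of whose vertices are good, and
$\mathrm{pr}\,z=[M]$ by (iv).

Finally, join each $s\in S_i$ to the identity by a path $s(t)$ in $H_i$, with
$s(0)=1$. A cell $c$ then defines a map
\[
\sigma\times[0,1]^I\to\Lambda\backslash(\wt M\times\Omega),\qquad
(p,(t_i))\mapsto\Big[p,\ \omega\prod_{i\in I}s_i(t_i)\Big],
\]
and these maps are compatible with faces. Suppose that $c$ has a good vertex. After
translating by $\Lambda$, that vertex is $(v,\omega')$ with $v$ a representative and
$\omega'\in\hat K$. The simplex $\sigma$ lies in the star of $v$, and $\hat\Sigma$ is
invariant under the right action, so the image of $c$ lies in $O$. These cells range
over a compact family. Subdividing them in the standard way turns $z$ into a
compactly supported measure cycle in $O$. Its projection to $M$ is the fundamental
cycle plus degenerate simplices. This contradicts Proposition \ref{obstruction}.
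\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The assertions about $r$ and $F$ are in Lemma \ref{blocks}. Let $\mu$ be an invariant
probability measure on $X-F$. By Proposition \ref{nottight}, it is enough to show that
$\mu$ would be tight in each of the three cases. Let $\Sigma$ be a non-empty finite
union of spheres $X_W$ with $W$ admissible. By Lemma \ref{nomeasure}, $\Sigma-F$ has
measure zero for every $N$-invariant probability measure.

In case (b), $\mu$ is ergodic under $SL(m,\Z)$; this is automatic if $\mu$ is mixing.
So $\mu$ is its own only $N$-ergodic component. Since $\mu(\Sigma)=0$, it is tight.

In cases (a) and (c) we will view $\mu$ as a measure on a compact metrizable
$\Gamma$-space $\bar X$, in which the closed $N$-invariant set
$\Sigma'=\bar X-(X-\Sigma)$ carries no $N$-invariant probability measure. This
suffices. Indeed, the $N$-invariant probability measures on $\bar X$ form a weakly
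compact set, and all of them vanish on $\Sigma'$. So some open neighbourhood of
$\Sigma'$ has measure at most $\epsilon$ for all of them, and we take $K$ to be its
complement.

In case (a), let $\bar X$ be the support of $\mu$. Then $\Sigma'\subset\Sigma-F$.

In case (c), the sets $X_W$ are $C^1$ submanifolds, being fixed sets of finite groups.
Let $\bar X$ be obtained from $X$ by replacing $F$ with its normal sphere bundle. The
action extends continuously to $\bar X$, and $\Gamma$ preserves the normal sphere at
each point of $F$. We must check that $N$ preserves no probability measure on such a
sphere. The normal space is the sum of the $n$ eigenlines $L_k$ of $D_{[n]}$, where
$L_k$ is tangent to $X_{\Q e_k}$. The matrix $E_{ji}$ fixes $L_k$ pointwise for
$k\neq i$. It acts with determinant $1$, because $\Gamma$ is perfect, and it acts
non-trivially, because it normally generates $\Gamma$. So it acts as a transvection,
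and its invariant measures on the sphere are carried by the hyperplane
$\bigoplus_{k\neq i}L_k$. For every $i$, some $E_{ji}$ lies in $N$. These $n$
hyperplanes meet only at the origin, so $N$ has no invariant measure on the sphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
If the action is not trivial, Theorem \ref{main2} gives $r=n-1$ and $F=\emptyset$.
Then $X-F$ is compact, and part (a) excludes an invariant probability measure.
\end{proof}

\section{Actions in dimension less than $2n-1$}

Here are some consequences whose hypotheses do not involve $F$.

\begin{corollary}
Let $n\geq32$, and let $SL(n,\Z)$ act continuously on a mod $2$ homology sphere of
dimension less than $2n-1$. Then every finite orbit is a single point. The action is
trivial if it is distal, or if it preserves a mixing probability measure of full
support, or if it is $C^1$ and preserves any probability measure of full support.
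\end{corollary}

\begin{proof}
Suppose that the action is not trivial, so that $X-F$ is open and non-empty. A finite
orbit in $X-F$ would contradict Theorem \ref{main2}(a). In a distal action every orbit
closure is minimal and carries an invariant probability measure \cite{Fu}, so an orbit
in $X-F$ would again contradict (a). A measure of full support gives $X-F$ positive
mass, and (b) or (c) applies to its normalized restriction to that set.
\end{proof}

We have not proved the statement that we would most like, which is that part (c) of
Theorem \ref{main2} holds for all continuous actions. For $r=n-1$ this is Theorem
\ref{main1}. For $n\leq r\leq2n-2$, the remaining case is an invariant measure on $X-F$
whose $N$-ergodic components keep a definite amount of mass arbitrarily close to $F$.
We conjecture that this case does not occur. We also expect Theorem \ref{main1} to hold
for every $n>2$. The number $32$ comes from the method: section 4 uses ten coordinates,
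and the eleven commuting blocks of section 5 use twenty-two more.

\begin{thebibliography}{BGV}

\bibitem[Bo1]{Bo1} A. Borel et al., \emph{Seminar on Transformation Groups}, Ann. of
Math. Studies 46, Princeton, 1960.

\bibitem[Bo2]{Bo2} A. Borel, Stable real cohomology of arithmetic groups II, in
\emph{Manifolds and Lie Groups}, Progr. Math. 14, Birkh\"auser, 1981.

\bibitem[Br]{Br} G. E. Bredon, \emph{Sheaf Theory}, 2nd ed., Springer, 1997.

\bibitem[BGV]{BGV} M. R. Bridson, F. Grunewald and K. Vogtmann, Actions of arithmetic
groups on homology spheres and acyclic homology manifolds, \emph{Math. Z.} 276 (2014).

\bibitem[BV]{BV} M. R. Bridson and K. Vogtmann, Actions of automorphism groups of free
groups on homology spheres and acyclic manifolds, \emph{Comment. Math. Helv.} 86 (2011).

\bibitem[BDZ]{BDZ} A. Brown, D. Damjanovi\'c and Z. Zhang, $C^1$ actions on manifolds by
lattices in Lie groups, \emph{Compos. Math.} 158 (2022).

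\bibitem[BFH]{BFH} A. Brown, D. Fisher and S. Hurtado, Zimmer's conjecture for actions
of $SL(m,\Z)$, \emph{Invent. Math.} 221 (2020).

\bibitem[EM]{EM} A. Eskin and G. Margulis, Recurrence properties of random walks on
finite volume homogeneous manifolds, in \emph{Random Walks and Geometry}, de Gruyter,
2004.

\bibitem[EK]{EK} S. Evra and T. Kaufman, Bounded degree cosystolic expanders of every
dimension, \emph{Proc. 48th ACM Symposium on Theory of Computing}, 2016.

\bibitem[Fu]{Fu} H. Furstenberg, The structure of distal flows, \emph{Amer. J. Math.}
85 (1963).

\bibitem[Ha]{Ha} S. K. Hansen, Measure homology, \emph{Math. Scand.} 83 (1998).

\bibitem[HT]{HT} M. W. Hirsch and W. P. Thurston, Foliated bundles, invariant measures
and flat manifolds, \emph{Ann. of Math.} 101 (1975).

\bibitem[HoT]{HoT} R. Howe and E. C. Tan, \emph{Non-Abelian Harmonic Analysis},
Springer, 1992.

\bibitem[Hs]{Hs} W. Y. Hsiang, \emph{Cohomology Theory of Topological Transformation
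Groups}, Springer, 1975.

\bibitem[KKL]{KKL} T. Kaufman, D. Kazhdan and A. Lubotzky, Isoperimetric inequalities
for Ramanujan complexes and topological expanders, \emph{Geom. Funct. Anal.} 26 (2016).

\bibitem[LM]{LM} H. Lee and N. Miller, Groups with Property (T) and the Zimmer program,
arXiv:2612.17293.

\bibitem[LS]{LS} J.-S. Li and B. Sun, Low degree cohomologies of congruence groups,
\emph{Sci. China Math.} 62 (2019).

\bibitem[Pa]{Pa} K. Parwani, Actions of $SL(n,\Z)$ on homology spheres,
\emph{Geom. Dedicata} 112 (2005); arXiv:math/0504189.

\bibitem[RHW]{RHW} F. Rodriguez Hertz and Z. Wang, Real-analytic actions of lattices in
$SL(n,\R)$ on compact $n$-manifolds, arXiv:2611.27055.

\bibitem[Su]{Su} D. Sullivan, La classe d'Euler r\'eelle d'un fibr\'e vectoriel \`a
groupe structural $SL_n(\Z)$ est nulle, \emph{C. R. Acad. Sci. Paris} 281 (1975).

\bibitem[Ye]{Ye} S. Ye, A survey of topological Zimmer's program, arXiv:2002.01206.

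\bibitem[Za]{Za} A. Zastrow, On the (non)-coincidence of Milnor--Thurston homology
theory with singular homology theory, \emph{Pacific J. Math.} 186 (1998).

\bibitem[Zi]{Zi} B. P. Zimmermann, $SL(n,\Z)$ cannot act on small spheres,
\emph{Topology Appl.} 156 (2009).

\end{thebibliography}

\end{document}
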